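\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\ep}{\varepsilon}
\newcommand{\LL}{{\cal L}}
\newcommand{\A}{{\cal A}}
\newcommand{\D}{{\cal D}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Even Integers as Sums of Two Primes and Three Powers of Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A theorem of Linnik [15], whose proof was simplified by Gallagher [2],
says that two primes and a bounded number $K$ of powers of 2 are enough
to represent any large even integer. Heath-Brown and Puchta [6] obtained
$K=13$, and $K=7$ on the Generalized Riemann Hypothesis (GRH). Pintz and
Ruzsa [16] found the conditional result independently, and reached $K=8$
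unconditionally. Johnston and Trudgian [11] then gave $K=6$ on GRH, and
deduced $K=7$ unconditionally from an estimate of Maynard, Pandey and
Radziwi\l\l. The best values in the literature are those of Li and Liu
[14], who prove $K=6$, and $K=5$ on GRH. They also announce $K=5$
unconditionally. Even under the Elliott--Halberstam conjecture, the
method of [11] gives only $K=4$.

We shall show, with no hypothesis, that three powers suffice.

\begin{theorem}
Each sufficiently large even integer $N$ can be written as
\[N=p+p'+2^{\nu_1}+2^{\nu_2}+2^{\nu_3}\]
with $p,p'$ prime and $\nu_i\ge 1$. The number of such representations
is $\gg N\log N$.
\end{theorem}

To describe the proof, fix a positive multiple $m$ of 12, and put
\[V=2(2^m-1),\qquad \lambda=V/\phi(V),\qquad \LL=\log N,\qquad
\gamma=0.94.\]
Let $L$ be the largest multiple of $m$ with $2^L\le N\LL^{-2}$. With
$e(x)=\exp(2\pi ix)$ we write
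\[z_c(\alpha)=\frac mL\sum_{\substack{1\le\nu\le L\\ \nu\equiv c\,(m)}}
e(2^\nu\alpha),\qquad
Y(\alpha)=\frac1m\sum_{c\bmod m}|z_c(\alpha)|^2,\]
and $\A_t=\{\alpha\bmod 1:Y(\alpha)\ge t\}$. If $J$ is a block of $\ell$
consecutive positive integers, with $m|\ell$, we define $Y_J$ in the same
way, averaging over $\nu\in J$. The following bound is proved in \S 7.

\begin{lemma}
Uniformly for $0\le t\le1$ we have
${\rm meas}\{\alpha:Y_J(\alpha)\ge t\}\ll 2^{-(\gamma t-\ep)\ell}$.
\end{lemma}

Let $f(n)=\LL$ if $n$ is a prime in $(N^{1/2},N]$, and $f(n)=0$
otherwise. Let $I$ be the indicator function of the integers in $[1,N]$
coprime to $V$, and set $f_0=f-\lambda I$. Writing
$\hat g(\alpha)=\sum g(n)e(n\alpha)$, we consider the measure
\[d\sigma=(\lambda N)^{-1}|\hat f_0(\alpha)|^2d\alpha.\]
Its total mass has order $\log N$. Our main estimate is that only a
bounded amount of this mass lies on $\A_t$, with a bound that does not
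deteriorate as $t$ decreases. The quantity $\eta(m)$ below is defined in
\S 2, where we show that it takes arbitrarily small values.

\begin{lemma}
Given $0<t\le1$ and $\ep>0$ there is an $\eta_0>0$ such that, if
$\eta(m)\le\eta_0$ and $N\ge N_0(t,\ep,m)$, then
$\sigma(\A_t)\le{\cal M}(t)+\ep$, where
\[{\cal M}(t)=\begin{cases}5-4\gamma t,& t\le0.27,\\
4-4\gamma t,&0.27<t\le0.365,\\ 0,&t>0.365.\end{cases}\]
\end{lemma}

There are two principal ingredients. The first is an estimate for
bilinear sums on $\A_t$, valid when this set is much too large for
pointwise bounds to be useful (Lemma 7). The second shows that a sieve
weight does not alter the mean square of the functions with which we
test $\sigma$ (Lemma 11).

Several ideas are borrowed. Large deviations of $\sum e(2^\nu\alpha)$
are central to [6] and [16], and the analogue of Lemma 1 without residue
classes is close to the estimate in [14; \S 5]. Lemma 11 uses the box
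norm argument of Gowers, and sieve weights of Goldston--Y\i ld\i r\i m
type, in the manner of Green and Tao [4]. The decompositions in \S 5
follow Harman's sieve method [5]. Weighting Cauchy's inequality by
residue classes, as we do in \S 6, was used for Romanov's problem by
Elsholtz and Schlage-Puchta [1].

We have not been able to reach $K=2$. By our approach this would require
$\int Yd\sigma<1$, whereas Lemma 2 gives about $1.48$, even if one
ignores the region in which $Y=o(1)$.

Throughout, $N$ is large in terms of all the fixed parameters, and
implied constants may depend on these. However, constants in $\ll_*$ and
$O_*(\ldots)$ are independent of $m$. A starred sum runs over reduced
residues. We write $\|\cdot\|_p$ for $\ell^p$ and $L^p$ norms, and
$\|x\|$ for the distance from $x$ to the nearest integer.

\section{Summation Over Powers of 2}

We begin with two consequences of Lemma 1. Let $J=(\nu_0,\nu_0+\ell]$.
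When $2^{\nu_0}\alpha$ moves by $2^{-\ell}$, the value of $Y_J$ changes
by $O(1/\ell)$. Hence if $\alpha$ is random, and $2^{\nu_0}\alpha$ lies
in each interval of length $2^{-\ell}$ modulo 1 with probability at most
$K2^{-\ell}$, then
\begin{equation}\label{block}
\PP(Y_J(\alpha)\ge t)\ll K2^{-(\gamma t-\ep)\ell}.
\end{equation}
Next, if $4\nmid q$ and $1\le H\le\min(q,N^{4/9})$, then uniformly in
$\beta$ and $t$ we have
\begin{equation}\label{coset}
q^{-1}\#\{a\bmod q:\,a/q+\beta\in\A_t\}\ll\LL H^{-0.705t+\ep}.
\end{equation}
To see this we may suppose that $H$ is large, and divide $[1,L]$ into
$\lceil\LL/\log H\rceil$ nearly equal blocks. Since
$\LL/\log H\ge9/4$, their lengths satisfy $H^{3/4-\ep}\ll2^\ell\ll H$.
By convexity, $Y\ge t$ forces $Y_J\ge t$ for one of the blocks. We now
apply (\ref{block}), noting that $3\gamma/4=0.705$.

Let $\D_k$ be the distribution of
$h=\sum_{i\le k}(2^{\nu_i}-2^{\nu_i'})$, where the pairs
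$(\nu_i,\nu_i')$ are chosen independently and uniformly from those in
$[1,L]^2$ with $\nu_i\equiv\nu_i'\pmod m$. Then $V|h$ and
$\E\,e(h\alpha)=Y(\alpha)^k$. In particular $Y$ has period $1/V$. For odd
$q$ let $o_m(q)$ be the order of $2^m$ modulo $q$. For any integer $h_0$
we have
\begin{equation}\label{prob}
\PP(q|h+h_0)\le\frac1{o_m(q)}+\frac mL,\qquad
\PP(h=h_0)\le\int_0^1Y^kd\alpha\ll_kL^{-k},
\end{equation}
the last bound being Zygmund's inequality for lacunary sums.

Let $C_0$ be a sufficiently large absolute constant, put $C=(1+C_0)^6$,
and define
\[\hh(h)=\prod_{p\nmid V}\Big(1+\frac{C_0(p,h)}{p^2}\Big),\qquad
\eta=\eta(m)=\sum_{\substack{q>1\\(q,V)=1}}
\frac{\mu^2(q)C^{\omega(q)}}{q\,o_m(q)}.\]
We shall always choose $m$ with $\eta\le1$. Note that
$\sum_{p\nmid V}p^{-2}\le\eta$. If $0<|h|\le N$, the primes $p>\LL^2$
contribute a factor $1+o(1)$ to $\hh(h)$. Expanding the product over the
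remaining primes and using (\ref{prob}), we find that
\begin{equation}\label{hav}
\E\,\one_{h+h_0\ne0}\,\big(\hh(h+h_0)^6-1\big)\ll_*\eta
\end{equation}
for fixed $k$, uniformly for $|h_0|\le N/2$.

\begin{lemma}
The infimum of $\eta(m)$ over multiples $m$ of $12$ is zero.
\end{lemma}

Let $H(m)=\sum_{q|2^m-1}\mu^2(q)C^{\omega(q)}/q$. The lower mean value
of $H(m\ell)$ over positive integers $\ell$ is at least
$H(m)(1+\eta(m))$. Suppose that $\eta(m)\ge2c>0$ whenever $12|m$. Taking
$\ell_1,\ell_2,\ldots$ independent and uniform on sufficiently long
initial intervals, chosen successively, we obtain
\[\E H(12\ell_1\cdots\ell_j)\ge(1+c)^j\]
for all $j$. On the other hand
\[\PP(e|12\ell_1\cdots\ell_j)\le12\tau_j(e)/e\le12\cdot4^{j^3}e^{-1/2},\]
since $\tau_j(p^a)p^{-a/2}$ is always at most $4^j$, and is at most 1 for
$p\ge j^2$. Any $q$ with $o_1(q)\le x$ divides
$\prod_{e\le x}(2^e-1)\le2^{x^2}$, so that the sum of
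$\mu^2(q)C^{\omega(q)}/q$ over such $q$ is $O((\log2x)^C)$. On splitting
at $o_1(q)=4^{4j^3}$ we get $\E H(12\ell_1\cdots\ell_j)\ll j^{3C}$. This
contradiction proves the lemma.

Our main term will involve the $V$-periodic functions
\[G_j(n)=\lambda\,\PP\big((n-2^{\nu_1}-\cdots-2^{\nu_j},V)=1\big)
\qquad(j=1,2),\]
in which the $\nu_i$ are independent and uniform on $[1,L]$.

\begin{lemma}
For even $N$, the mean of $\{G_1(n)G_2(N-n)\}^{1/2}$ over $n\bmod V$ is at
least $0.855$.
\end{lemma}

The prime 2 contributes a factor 1, so in this proof we replace $V$ by
$2^m-1$. We use $\E$ for the mean over $n$. By Parseval's identity
$\E G_j^2$ is a subsum of
\[\sum_{q\ {\rm odd}}\frac{\mu^2(q)}{\phi^2(q)}
\sideset{}{^*}\sum_{a\bmod q}
\Big|\frac1{o_1(q)}\sum_{\nu\le o_1(q)}e(a2^\nu/q)\Big|^{2j}.\]
This is the constant $1+A(j)$ of Khalfalah and Pintz; see [14; \S 3].
Their bounds [13; Theorem 2] give
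\begin{equation}\label{KP}
\E G_1^2<1.2793,\qquad\E G_2^2<1.0555.
\end{equation}

Let $g_j(r)$ be the mean of $G_j$ on the class $r\bmod105$. Since 2 has
coprime orders modulo 15 and 7, this is a product of a factor modulo 15
and a factor modulo 7, each of mean 1. The factors are proportional to
the number $N_j(r)$ of $j$-tuples of powers of 2 whose sum differs from
$r$ by a unit. These numbers are constant on orbits under doubling, and
are as follows.
\[\begin{array}{l|ccccc|ccc}
&\multicolumn{5}{c|}{\mbox{modulo }15}&\multicolumn{3}{c}{\mbox{modulo }7}\\
r&0&1&3&5&7&0&1&3\\ \hline
\mbox{size of orbit}&1&4&4&2&4&1&3&3\\
N_1(r)&4&2&3&2&1&3&2&3\\
N_2(r)&4&10&7&10&9&9&8&7\end{array}\]
Thus $\E g_1^2>1.21527$ and $\E g_2^2>1.0485$, while $0<g_1\le35/16$ and
$0.4253<g_2<1.368$. A dash will denote evaluation at $N-n$. The
rearrangement inequality shows that
\begin{align}
\E(g_1g_2')^{1/2}&\ge
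\frac{4+4\sqrt{21}+4\sqrt{18}+2\sqrt{20}+4\sqrt{10}}{64}\cdot
\frac{3\sqrt{21}+\sqrt{24}+8+\sqrt{18}}{\sqrt{972}}\nonumber\\
&>0.9426.\label{aff}
\end{align}

For $X_1,X_2\ge-1$ one has
\[2\{(1+X_1)(1+X_2)\}^{1/2}\ge2+X_1+X_2-(X_1^2-X_1X_2+X_2^2).\]
Indeed, with $1+X_1=a^2$ and $1+X_2=b^2$, the difference of the two sides
is $(a^2+b^2-1)^2+ab(2-3ab)$. This is non-negative for $0\le ab\le2/3$,
and is at least $(ab-1)^2$ for larger $ab$. Taking $G_1=g_1(1+X_1)$ and
$G_2'=g_2'(1+X_2)$, we obtain
\begin{equation}\label{minorant}
\E(G_1G_2')^{1/2}\ge
\E(g_1g_2')^{1/2}\{1-\tfrac12(X_1^2-X_1X_2)-\tfrac12X_2^2\}.
\end{equation}
From (\ref{KP}) we have
\begin{equation}\label{X2}
\E(g_1g_2')^{1/2}X_2^2\le(35/16)^{1/2}(0.4253)^{-3/2}(1.0555-1.0485)<0.038.
\end{equation}

Let $W$ be the product of the primes $p\ge11$ dividing $V$, and put
$c_W=\prod_{p|W}(1-(p-1)^{-2})>0.9657$. Since
\[\frac W{\phi^2(W)}\#\{n\bmod W:(n(n+h),W)=1\}
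=c_W\sum_{d|(h,W)}\prod_{p|d}\frac1{p-2},\]
the conditional means on the class $r\bmod 105$ satisfy
$\E(G_1G_2'|r)\ge c_Wg_1g_2'$ and $\E(G_1^2|r)=c_Wg_1^2+Z(r)$. Here $Z$
is a linear combination, with non-negative coefficients, of the functions
\[Z_e(r)=\PP\big(((r-2^\nu)(r-2^{\nu'}),105)=1\mbox{ and }
e|\nu-\nu'\big)\qquad(e|12).\]
(A divisor $d>1$ gives a multiple of $Z_e$ with $e=(o_1(d),12)$.)
Therefore $\E(X_1^2-X_1X_2|r)\le Z/g_1^2$, and (\ref{KP}) yields
$\E Z<0.1058$.

The ratio $\E(g_1^{-3/2}Z_e)/\E Z_e$ also factorizes. It may be read off
from the table, on noting that when $N_1(r)=2$ modulo 15 the two
exponents have the same parity. The factor modulo 15 is less than $0.84$,
$0.97$ or $1.077$ according as $(e,4)=1,2$ or 4. The factor modulo 7 is
less than $0.96$ or $1.016$ according as $(e,3)=1$ or 3. Hence
\[\E(g_1g_2')^{1/2}(X_1^2-X_1X_2)\le
1.368^{1/2}\times1.077\times1.016\times0.1058<0.136.\]
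With (\ref{aff}), (\ref{minorant}) and (\ref{X2}), this proves Lemma 4.

\section{The Major Arcs}

Our major arcs include denominators with a large power of 2. For a
constant $A$, let $\MM$ be the union of the arcs
\[|\alpha-a/q|\le4N^{-1/4}2^{-j},\qquad(a,q)=1,\]
for which $q=2^jq'$, with $2^j\le N^{3/4}$ and $q'\le\LL^A$ odd. Only
$O(\LL^{A+1})$ denominators occur.

\begin{lemma}
For any fixed $A$ we have $\int_{\MM}Yd\sigma\ll_*\eta$, the implied
constant being absolute.
\end{lemma}

Since $\sum_{n\le N}(f(n)-\Lambda(n))^2=o(N)$, we may replace $f$ by
$\Lambda\one_{[1,N]}$. Let $v(\beta)=\sum_{n\le N}e(n\beta)$. Fix $q$ as
above and put $H=2^jN^{1/5}$. We claim that
\begin{equation}\label{major}
\sideset{}{^*}\sum_{a\bmod q}\int_{-1/H}^{1/H}
\Big|\sum_{n\le N}\Lambda(n)e(n(a/q+\beta))
-\frac{\mu(q)}{\phi(q)}v(\beta)\Big|^2d\beta\ll_BN\LL^{-B}
\end{equation}
for every $B$. This is the usual mean square estimate for primes in short
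intervals. Expansion in characters, Gallagher's lemma and the explicit
formula bound the left side by
\[\LL^{O(1)}\Big\{H+\sum_{\chi\bmod q}\ \sum_{|\Im\rho|\le N}
N^{\max(2\Re\rho-1,0)}\min\Big(1,\frac N{H|\Im\rho|}\Big)^2\Big\},\]
where $\rho$ runs over the non-trivial zeros of $L(s,\chi)$. By Huxley
[8] and Jutila [12], the total number of zeros with $\Re\rho\ge x\ge1/2$
and $|\Im\rho|\le T$ is $\ll(qT)^{(12/5+\ep)(1-x)}$. Now
$qN/H\le N^{4/5}\LL^A$ and $\frac{12}5\cdot\frac45<2-\frac1{20}$. So our
bound is
\[\ll N\LL^{O(1)}\big(N^{-1/20}+N^{-(1-x_0)/20}\big),\]
where $x_0$ is the largest real part that occurs. Iwaniec
[9; Theorem 2] shows that
$1-\Re\rho\gg\{\log d+(\LL\log\LL)^{3/4}\}^{-1}$, where
$d=\prod_{p|q}p$, except possibly for a real zero of a real character.
Real characters modulo $q$ have conductor at most $8\LL^A$, and are
covered by Siegel's theorem. Thus $1-x_0\ge\LL^{-4/5}$, and
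(\ref{major}) follows.

We also have
\[\lambda\hat I(\alpha)=\sum_{r|V}\frac{\mu(r)}{\phi(r)}
\sideset{}{^*}\sum_{b\bmod r}v(\alpha-b/r).\]
On the arcs with denominator $q$, the terms with $r\ne q$ have mean
square $O(q)$. If $q|V$, the terms with $r=q$ cancel the main term in
(\ref{major}), to the same accuracy. The main terms that remain have
$q=q_1q_2$ square-free, with $q_1|V$, $(q_2,V)=1$ and $1<q_2\le\LL^A$. By
(\ref{prob}),
\[\frac1{\phi^2(q)}\sideset{}{^*}\sum_{a\bmod q}
\int_0^1|v(\beta)|^2Y(a/q+\beta)d\beta\le
\frac N{\phi(q_1)}\frac{q_2}{\phi^2(q_2)}
\Big(\frac1{o_m(q_2)}+\frac mL\Big).\]
The sum of these bounds is at most $\lambda N(\eta+o(1))$, which proves
the lemma.

\section{The Minor Arcs}

Linear sums are easily dealt with.

\begin{lemma}
Let $t,\delta,B>0$ and $D\le N^{(1+\gamma t)/2-\delta}$. Suppose that
\[g(n)=I(n)\sum_{d|n,\,d\le D}a_d\one_{J_d}(n),\]
where the $J_d$ are intervals and $a_d\ll(\tau(d)\LL)^{O(1)}$. If $A$ is
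large enough then
$\int_{\A_t\setminus\MM}|\hat g|^2d\alpha\ll N\LL^{-B}$.
\end{lemma}

Put $K(\beta)=\min(N,\|\beta\|^{-1})$. We detect $(n,V)=1$ by the
M\"obius function, and divisibility by additive characters, to get
\[\hat g(\alpha)\ll\LL^{O(1)}\sum_{q\le VD,\,4\nmid q}q^{\ep-1}
\sideset{}{^*}\sum_{a\bmod q}K(\alpha-a/q).\]
Outside $\MM$, the terms with $q\le\LL^A$ total $O(N^{1/4+\ep})$. For a
range $Q\le q<2Q$ the fractions are $(2Q)^{-2}$-spaced, so that
$\sum_{a/q}K(\alpha-a/q)\ll N+Q^2\LL$. The mean square over $\A_t$ of
this part of the sum is therefore
\[\ll\LL^{O(1)}Q^{2\ep}(N+Q^2)\,
\sup_\beta Q^{-2}\#\{a/q:\,a/q+\beta\in\A_t\}.\]
The supremum is $O(N^{-\gamma t+\ep})$ if $Q^2\ge N$, by (\ref{block}).
Otherwise it is $O(\LL Q^{-t/3})$, by (\ref{coset}) with $H=Q^{1/2}$. The
lemma follows.

For the rest of this section $(t,\theta_0)$ will be one of the two pairs
in the following table.
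\[\begin{array}{cc|ccc}t&\theta_0&\xi&\kappa_0&\kappa_1\\ \hline
0.365&1/4&1/8&0.413&0.627\\ 0.27&1/8&1/14&0.409&0.558\end{array}\]
We fix $\delta_0>0$ and take $M=N^\theta$ with
$\delta_0\le\theta\le\theta_0$.

\begin{lemma}
Let $|a_p|\le1$, and let $b$ be supported on $[1,N/M]$, with
$\|b\|_2^2\ll\LL^{B}N/M$. Put
\[S(\alpha)=\sum_{M<p\le2M}a_p\hat b(p\alpha).\]
If $A$ is large enough in terms of $B$ and $\delta_0$, then
$\int_{\A_t\setminus\MM}|S|^2d\alpha\ll N\LL^{-B}$.
\end{lemma}

Two preliminary results are needed. The first gives a majorant for $\A_t$
with small mean and with Fourier coefficients of small total size.

\begin{lemma}
There is a trigonometric polynomial
$\Phi(\alpha)=\sum_{|h|<N}\Phi_he(h\alpha)\ge0$ such that $\Phi\ge1$ on
$\A_t$ and $\Phi_0\ll M^{-1.004}$. Moreover, if $j\ge0$, $T\ge1$ and
$2^jT=N^u$, then
\begin{equation}\label{weight}
\sum_{2^j|h,\ |h|<N/T}|\Phi_h|\ll M^{\kappa_0-\kappa_1\min(u,3/4)}.
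\end{equation}
\end{lemma}

We use the Laguerre polynomial $L_n$. It satisfies $|L_n(x)|\le e^{x/2}$
for $x\ge0$, and its zeros $x_i$ lie in $(0,4n+3)$, with $\sum x_i=n^2$
and $\sum x_i^2\le2n^3$; see Szeg\H o [17]. Put $X=\gamma\LL$ and
$n=[\xi tX\theta/\theta_0]$, and define
\[\Phi(\alpha)=L_n(XY(\alpha))^2/L_n(Xt)^2.\]
Thus $2n=s\log M+O(1)$, where $s=2\xi\gamma t/\theta_0$. The zeros are
less than $0.51Xt$, so $\Phi\ge1$ on $\A_t$. Since
$\log(1-y)\ge-y-0.8y^2$ for $0\le y\le0.51$, we have
\[|L_n(Xt)|\ge e^{-b_0n}(Xt)^n/n!,\qquad b_0=\xi+1.6\xi^2.\]
Lemma 1 gives $\int e^{XY}d\alpha\ll N^\ep$, whence
$\Phi_0\ll M^{\ep-s(\log(e/\xi)-b_0)}$. The values of
$s(\log(e/\xi)-b_0)$ in the two cases are $1.0050\ldots$ and
$1.032\ldots$, as required.

For (\ref{weight}) we may assume, by monotonicity, that $u\le3/4$. The
Fourier coefficients of $Y$ are non-negative, and the coefficients of
$L_n$ alternate in sign. So the $|\Phi_h|$ are bounded by the Fourier
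coefficients of $\Phi^+=L_n(-XY)^2/L_n(Xt)^2$. By the inequality of the
means,
\[\Phi^+\le\{e^{b_0}(Y+\xi t)/t\}^{2n}.\]
On inserting a Fej\'er kernel we see that the left side of
(\ref{weight}) is $\ll\E\,\Phi^+(a/2^j+\beta)$, with $a$ uniform modulo
$2^j$ and $\beta$ uniform on $[-T/N,T/N]$.

Write $2^j=N^{u_1}$ and $T=N^{u_2}$. Let $J_1$ and $J_2$ consist of the
first $j$ and the last $\log_2T$ elements of $[1,L]$, the lengths being
rounded down to multiples of $m$. Then $Y_{J_2}$ depends only on $\beta$.
Applying (\ref{block}) to $a$, and then to $\beta$, we find that
\[\PP(Y_{J_1}\ge y_1^2,\ Y_{J_2}\ge y_2^2)\ll
N^{\ep-\gamma(u_1y_1^2+u_2y_2^2)}.\]
If $Y_{J_i}=y_i^2$, Minkowski's inequality gives $Y^{1/2}\le1-w+o(1)$,
where $w=\sum u_i(1-y_i)\le3/4$. The function $\log((1-w)^2+\xi t)$ is
concave on $[0,3/4]$, because $\xi t<1/16$. Bounding it by its tangent at
0, we obtain
\[\Phi^+\ll M^{\kappa-2s'w+\ep},\qquad
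\kappa=s\Big(b_0+\log\frac{1+\xi t}t\Big),\quad s'=\frac s{1+\xi t}.\]
Since $2s'\theta y-\gamma y^2\le\theta^2s'^2/\gamma$, it follows that
\[\E\,\Phi^+\ll M^{\kappa-\kappa'u+\ep},\qquad
\kappa'=2s'-\theta_0s'^2/\gamma.\]
In the first case $\kappa=0.4125\ldots$ and $\kappa'=0.6276\ldots$, and
in the second $\kappa=0.4084\ldots$ and $\kappa'=0.5583\ldots$. This
proves Lemma 8.

The second result says that a combination of few characters cannot be
concentrated on $\A_t$.

\begin{lemma}
Let $q$ be odd and $1\le D\le\min(q,N^{4/9})$. If $G$ is a linear
combination of at most $R$ characters modulo $q$, then uniformly in
$\beta$ we have
\[\sum_{\substack{a\bmod q\\ a/q+\beta\in\A_t}}|G(a)|^2\ll
q^\ep\LL^2\{1+R(D/q)^{1/2}\}D^{-\theta_0}\sum_{a\bmod q}|G(a)|^2.\]
\end{lemma}

Suppose that $\sum|G(a)|^2=1$. If $(h,q)=d$, then
$|\sum_a\chi(a)e(ah/q)|\le(qd)^{1/2}$ for every character $\chi$ modulo
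$q$. Hence
\[\sum_a|G(a)|^2e(ah/q)\ll\min\{1,q^\ep R(d/q)^{1/2}\}
\ll q^\ep\{1+R(D/q)^{1/2}\}D^{(x-1)/2},\]
where $\min(d,D)=D^x$. We majorize $\one_{\A_t}$ by $(Y/t)^k$, with
$k=\lceil0.24\log D\rceil+1$, and expand $Y^k$ as an average over $h$
with distribution $\D_k$. By (\ref{coset}) and partial integration,
\[\PP(d|h)=\frac1d\sum_{a\bmod d}Y(a/d)^k\ll
\LL^2D^\ep\max_{0<y\le1}D^{0.24\log y-0.705xy}.\]
There are $O(q^\ep)$ divisors $d$, so it remains to check that
\[0.24\log(1/t)+\frac{x-1}2+\max_{0<y\le1}(0.24\log y-0.705xy)
\le-\theta_0\]
for $0\le x\le1$. The left side is convex in $x$. At $x=0$ and $x=1$ it
is less than $-0.256$ when $t=0.365$, and less than $-0.184$ when
$t=0.27$. The lemma follows.

\medskip
We now prove Lemma 7. Let $\delta>0$ be small in terms of $\delta_0$, and
let $\ep$ be small in terms of $\delta$. The variables $p,p'$ run over
the primes in $(M,2M]$. Put
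\[\Xi(\alpha)=\sum_{p'}\ \sum_{n\ne0,\ \|n\alpha\|\le1/M}|\Phi_{p'n}|,\]
and split $\A_t\setminus\MM$ into the set ${\cal B}_0$ on which
$\Xi\le N^{-\delta}$, and the remainder ${\cal B}_1$.

\medskip\noindent{\it The set ${\cal B}_0$.}
Write ${\cal E}_pg(\beta)=p^{-1}\sum_{a\bmod p}g((\beta+a)/p)$, and
\[\Gamma(\beta)=\sum_{p'}{\cal E}_{p'}\Phi(\beta)
=\sum_{p'}\sum_n\Phi_{p'n}e(n\beta)\ge0.\]
If $g$ is supported on ${\cal B}_0$, Cauchy's inequality gives
$|\sum a_p{\cal E}_pg|^2\le\Gamma\sum{\cal E}_p|g|^2$. Therefore
\[\Big|\int gS\,d\alpha\Big|^2
=\Big|\int\hat b\sum_pa_p{\cal E}_pg\,d\beta\Big|^2
\le\|b\|_2^2\int|g(\alpha)|^2\sum_p\Gamma(p\alpha)\,d\alpha.\]
We extend the last sum to all integers, using a non-negative weight whose
Fourier transform is supported on $[-1/M,1/M]$. This shows that it is
$\ll M(M\Phi_0+\Xi(\alpha))$. By duality,
\[\int_{{\cal B}_0}|S|^2d\alpha\ll N\LL^B(M^{-0.004}+N^{-\delta}),\]
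which is satisfactory.

\medskip\noindent{\it Covering ${\cal B}_1$ by arcs.}
Consider a term of $\Xi(\alpha)$, and put $h=p'n$. Let $T$ be the power
of 2 with $N/2T\le|h|<N/T$. Then there is a $q|n$, with $qT\le N/M$, such
that $\alpha$ lies in
\[\MM(q,T)=\bigcup_{(a,q)=1}\{\alpha:|\alpha-a/q|\le4T/N\}.\]
Each $h$ arises from $O(1)$ primes $p'$. So if we set
\[\varpi(q,T)=\min\Big(1,\ N^\delta\sum_{q|h,\ 0<|h|<N/T}|\Phi_h|\Big),\]
then $\sum_{qT\le N/M}\varpi(q,T)\one_{\MM(q,T)}\gg1$ on ${\cal B}_1$.

Let $S_q$ be the sum $S$ with the $O(1)$ primes $p|q$ omitted, so that
$|S-S_q|^2\ll\sum_p|\hat b(p\alpha)|^2$ for every $q$. By (\ref{coset}),
\[\sum_p\int_{\A_t}|\hat b(p\alpha)|^2d\alpha
=\sum_p\int|\hat b|^2{\cal E}_p\one_{\A_t}\,d\beta
\ll N\LL^{B+1}M^{-t/2}.\]
It therefore suffices to estimate
\begin{equation}\label{arcs}
\sum_{qT\le N/M}\varpi(q,T)J(q,T),\qquad
J(q,T)=\int_{\MM(q,T)\cap\A_t\setminus\MM}|S_q|^2d\alpha.
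\end{equation}
We divide this into $O(\LL^3)$ parts. In each, $T$ and $j$ are fixed, and
$q=2^jq'$ with $q'$ odd and $Q\le q'<2Q$. Write $Q=N^c$ and $2^jT=N^u$,
so that $c+u\le1$.

\medskip\noindent{\it A single denominator.}
Fix a smooth function $\psi$, supported on $[-9,9]$ and equal to 1 on
$[-8,8]$. On $(\mathbb{Z}/q\mathbb{Z})^\times\times\mathbb{R}$ define
\[B_q(a,\beta)=\hat b(a/q+\beta)\,\psi(\beta N/MT).\]
The spacing of the fractions $a/q$ shows that
\begin{equation}\label{overlap}
\|B_q\|_2^2\ll\|b\|_2^2,\qquad
\sum_{Q\le q'<2Q}\|B_q\|_2^2\ll(1+N^{2c+u+\theta-1})\|b\|_2^2.
\end{equation}
For $|\beta|\le4T/N$ we have
$S_q(a/q+\beta)=\sum_{p\nmid q}a_pB_q(pa,p\beta)$. We expand in
characters of $a$, and take Mellin transforms on each of the half-lines
$\pm\beta>0$. The operator applied to $B_q$ then becomes multiplication
by
\[\mathfrak{a}(\chi,\tau)=\sum_pa_p\chi(p)p^{-1/2+i\tau}.\]
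Since $|\mathfrak{a}|^2\le M$, Plancherel's theorem gives
$J(q,T)\ll M\|B_q\|_2^2$. We claim that when $Q\ge2$ one has the better
bound
\begin{equation}\label{single}
J(q,T)\ll\LL^{O(1)}Q^\ep M^{1-v}\|B_q\|_2^2+N^{-2},\qquad
v=\min\Big(c,\frac{4c}{9c+6u'}\Big),
\end{equation}
where $u'=u+\delta$. The exponent $O(1)$ depends only on $\delta_0$. Note
that $c/3\le v\le4/9$.

We have $\|(\beta\partial_\beta)^rB_q\|_2\ll_rT^rN^2$ for every $r$, so
the range $|\tau|>TN^\delta$ is negligible. The pairs $(\chi,\tau)$ with
$|\mathfrak{a}|^2\le M^{1-v}$ make an acceptable contribution. The rest
fall into $O(\LL)$ sets, on each of which
$|\mathfrak{a}|^2\asymp M^{1-w}$ for some $w\in[0,v]$. Fix one such set,
and let $R$ be the number of characters occurring in it.

We apply Huxley's large values theorem, in the form given in
[10; Theorem 9.18]. It implies that if $G=\sum_{n\le X}|c_n|^2$, the
number of $\chi\bmod q$ for which
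$|\sum_{n\le X}c_n\chi(n)n^{i\tau}|\ge U$ for some $|\tau|\le T'$ is
\[\ll(GXU^{-2}+G^3XqT'U^{-6})(\log2qT'X)^{O(1)}\qquad(T'\ge1).\]
We use this for $\mathfrak{a}^k$, where $k=[c/(2v\theta)]$. Thus
$2\le1/(2\theta_0)\le k\ll1$ and $c/(3v)\le k\theta\le c/(2v)$. We obtain
\[R\ll\LL^{O(1)}\big(M^{kw}+N^{c+u'}M^{k(3w-2)}\big)
\ll\LL^{O(1)}Q^{1/2}M^{-k(v-w)},\]
because $kv\theta\le c/2$ and $c+u'-(2-3v)c/(3v)\le c/2$.

Write $a/q=a'/q'+a''/2^j$. For fixed $a''$ and $\beta$, the part of $S_q$
under consideration is a combination of at most $R$ characters of
$a'\bmod q'$. We apply Lemma 9 with
\[D=M^{(v-w)/\theta_0}\le N^v\le\min(Q,N^{4/9}).\]
Since $k\ge1/(2\theta_0)$ we have $R(D/q')^{1/2}\ll\LL^{O(1)}$. So this
part has mean square $\ll\LL^{O(1)}Q^\ep M^{w-v}M^{1-w}\|B_q\|_2^2$ on
$\A_t$, and (\ref{single}) follows.

\medskip\noindent{\it Summation over the denominators.}
By (\ref{weight}) and the divisor bound,
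\begin{equation}\label{wsum}
\sum_{Q\le q'<2Q}\varpi(q,T)\ll N^{2\delta}M^{\kappa_0-\kappa_1\min(u,3/4)}.
\end{equation}
If $u>3/4$ this is $O(M^{-0.001})$, and the bound
$J(q,T)\ll M\|b\|_2^2$ is enough. If $u\le3/4$ we may suppose that
$2Q>\LL^A$, since otherwise the arcs lie in $\MM$.

Suppose first that $2c+u'+\theta-1\le\theta v$. We then use
$\varpi\le1$, (\ref{overlap}) and (\ref{single}). They show that our part
of (\ref{arcs}) is
\[\ll N\LL^{B+O(1)}Q^\ep(Q^{-\delta_0/3}+N^{-\delta}),\]
which is satisfactory if $A$ is large.

In the remaining case we have $2c+u'>1-\theta_0+\theta_0v$. We claim that
\begin{equation}\label{vbound}
v\ge\kappa_0-\kappa_1u+0.001.
\end{equation}
If $v=c$ then $v>(1-\theta_0-u')/(2-\theta_0)$. This is $(3-4u')/7$ or
$(7-8u')/15$, and (\ref{vbound}) follows. Otherwise
\[v=\frac49-\frac{8u'}{3(9c+6u')},\qquad
9c+6u'\ge\max\Big(4,\ \frac92(1-\theta_0)+\frac32u'\Big).\]
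For $\theta_0=1/4$ it is now enough to note that
$4/9-2u/3>0.414-0.627u$ on $[0,3/4]$. For $\theta_0=1/8$ it is enough to
note that the quadratic
\[\Big(\frac49-0.41+0.558u\Big)\Big(\frac{63}{16}+\frac{3u}2\Big)
-\frac{8u}3\]
has no real root. Thus (\ref{vbound}) holds when $\delta$ is small.
Combining it with (\ref{single}), (\ref{wsum}) and the first bound in
(\ref{overlap}), we get a contribution $O(N^{1+3\delta}M^{-0.001})$ to
(\ref{arcs}). This completes the proof of Lemma 7.

\section{A Mean Square Estimate}

In this section we establish Lemma 2. For a smooth, compactly supported
real function $\psi$ with $\psi(0)=1$, write
\begin{equation}\label{Omega}
\Omega_\psi(n)=\sum_{d|n}\mu(d)\psi\Big(\frac{\log d}\LL\Big)
=\int_{-\infty}^\infty k(x)\prod_{p|n}(1-p^{-(1+ix)/\LL})\,dx,
\end{equation}
where $k$ is the rapidly decreasing function given by
$e^y\psi(y)=\int k(x)e^{-ixy}dx$. Put
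\[\Psi_1(n)=\LL\int_1^\infty\prod_{p|n}
\min\Big(4,\frac{x\log p}\LL\Big)\frac{dx}{x^{10}},\qquad
\Psi=(\lambda+\Psi_1)I.\]
Then $|f_0|\ll_*\Psi$, and (\ref{Omega}) shows that
$\LL2^{\omega(n)}|\Omega_\psi(n)|\ll_*\Psi_1(n)$.

We fix $\psi$, with support inside $(-1,1/8)$, so that
$c_\psi=\int_0^\infty\psi'(y)^2dy$ is as close to 8 as we wish. We write
$\Omega=\Omega_\psi$, and define the sieve weight
\[w=c_\psi^{-1}\LL\,\Omega^2I\ll_*\Psi.\]

\begin{lemma}
Let $1\le r\le4$, and let $h_1,\ldots,h_r$ be random multiples of $V$, of
size $O(2^L)$. Suppose that each difference $h_i-h_j$ with $i\ne j$ is
the sum of a variable with distribution $\D_{300}$ and an independent
variable. Then
\[\E\sum_n\prod_{i\le r}\Psi(n+h_i)\ll_*\lambda^{r-1}N,\qquad
\E\sum_n\prod_{i\le r}w(n+h_i)=(1+O_*(\eta))\lambda^{r-1}N.\]
\end{lemma}

Let $\Delta=\prod_{i<j}(h_i-h_j)$. We have
$\sum\Psi(n)^4\ll N\LL^{259}$, so (\ref{prob}) shows that the event
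$\Delta=0$ contributes $o(N)$. By (\ref{hav}) and H\"older's inequality,
$\E\one_{\Delta\ne0}(\hh(\Delta)-1)\ll_*\eta$.

We use Henriot's uniform version [7; Corollary 2] of the Nair--Tenenbaum
bound, in each reduced class modulo $V$. For $\Delta\ne0$, and
multiplicative functions $F_i$ taking values in $[0,4]$ at prime powers,
it gives
\[\sum_n\prod_i(IF_i)(n+h_i)\ll_*\hh(\Delta)\frac N\lambda
\prod_i\exp\Big(\sum_{p\le N,\,p\nmid V}\frac{F_i(p)-1}p\Big).\]
The exponential is 1 if $F_i=1$, and is $\ll_*x^4\lambda/\LL$ if
$F_i(p)=\min(4,x\log p/\LL)$. This proves the first assertion.

For the second we expand the divisor sums and count $n$ by the Chinese
Remainder Theorem. There are at most eight divisors, each bounded by a
fixed power of $N$ less than $N^{1/8}$, so the error is $o(N)$. The main
term is
\[(1+o(1))\frac N\lambda\Big(\frac\LL{c_\psi}\Big)^r
\int\prod_{p\nmid V}E_p\prod_ik(x_i)k(x_i')\,dx_i\,dx_i',\]
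where, with $s_i=(1+ix_i)/\LL$ and $s_i'=(1+ix_i')/\LL$, the Euler factors
satisfy
\[E_p=\Big(1+O_*\Big(\frac{(p,\Delta)}{p^2}\Big)\Big)
\prod_i\big(1-p^{-1-s_i}-p^{-1-s_i'}+p^{-1-s_i-s_i'}\big)\]
with an absolute constant. The first factors multiply to
$1+O_*(\hh(\Delta)-1)$. We may restrict the integral to
$|x_i|,|x_i'|\le\LL^{1/2}$. Comparison with
$\zeta(1+s_i+s_i')/\zeta(1+s_i)\zeta(1+s_i')$ then shows that the product
over $p\nmid V$ of the factors with index $i$ is
\[(1+o(1))\frac\lambda\LL\frac{(1+ix_i)(1+ix_i')}{2+ix_i+ix_i'}.\]
The last fraction, integrated against $k(x_i)k(x_i')$, gives $c_\psi$.
This proves the lemma.

\begin{lemma}
Let $P$ be a fixed real polynomial divisible by $Y^{600}$, and define $F$
by $\hat F=P(Y)\hat f_0$. Then
\[\sum_nw(n)F(n)^2=\lambda^2N\Big(\int P(Y)^2d\sigma+O_*(\eta^{1/4})\Big).\]
\end{lemma}

More precisely, only the upper bound implicit here will be used, and it
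follows at once from the estimate
\begin{equation}\label{box}
\sum_nw_0(n)F(n)^2\ll_*\eta^{1/4}\lambda^2N,\qquad w_0=w-\lambda I,
\end{equation}
since $\sum F^2=\lambda N\int P(Y)^2d\sigma$. The lower bound follows too,
since the fourth moment estimate below shows that the $O(2^L)$ points of
the support of $F$ outside $[1,N]$ contribute $o(N)$ to $\sum F^2$.

To prove (\ref{box}), let $a,a',b,b'$ be independent with distribution
$\D_{300}$. We have $F(n)=\E\,G(n-a)$, where
$\hat G=Y^{-300}P(Y)\hat f_0$. Both $F$ and $G$ are fixed linear
combinations of averages of $f_0$ over distributions $\D_k$ with
$k\ge300$. Thus Lemma 10 gives $\|F\|_4^4,\|G\|_4^4\ll_*\lambda^3N$. The
substitution $n=x+a+b$ produces
\[\sum_nw_0(n)F(n)^2=\sum_x\E\,w_0(x+a+b)G(x+a)G(x+b).\]
By two applications of Cauchy's inequality, the expectation is at most
$Z(x)^{1/4}\,\E\,G(x+a)^2$ in modulus, where
\[Z(x)=\E\,w_0(x+a+b)w_0(x+a'+b)w_0(x+a+b')w_0(x+a'+b')\ge0.\]
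We expand $w_0=w-\lambda I$ and apply Lemma 10. The main terms cancel,
leaving $\sum_xZ(x)\ll_*\eta\lambda^3N$. (Here the factors $I$ only change
the range of summation by $O(2^L)$, which does not affect the proof of
Lemma 10.) Moreover $Z$ is supported on $O_*(N/\lambda)$ integers.
H\"older's inequality therefore bounds our sum by
\[\ll_*\|G\|_4^2\,(N/\lambda)^{1/4}(\eta\lambda^3N)^{1/4}
\ll_*\eta^{1/4}\lambda^2N,\]
as required.

\medskip
We turn to Lemma 2. Choose $t'<t$, close to $t$ and in the same one of
the three ranges. Take $\delta>0$ small, and put
$D=N^{(1+\gamma t')/2-2\delta}$. Write
$\Lambda_R(n)=\sum_{d|n,\,d\le R}\mu(d)\log(R/d)$, and let $\rho$ be the
indicator function of the integers with no prime factor
$p\le N^{\theta_0}$. We approximate $f$ by a function $g$, as follows.
\begin{itemize}
\item[(i)] If $t\le0.27$, let $g=I\Omega\Lambda_R$ with $R=DN^{-1/8}$.
\item[(ii)] If $0.27<t\le0.365$, let $g=I\rho\Lambda_R$ with $R=D$ and
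$\theta_0=1/8$.
\item[(iii)] If $t>0.365$, take $\theta_0=1/4$ and
\[g(n)=\LL I(n)\rho(n)\Big(1-\sum_{p|n,\ p^2<n}1
+2\sum_{\substack{p_1p_2|n\\ p_1<p_2,\ p_1p_2^2<n}}1\Big).\]
\end{itemize}
In case (iii) the bracket is 1 at primes, and vanishes at the square-free
composite $n\le N$ with $\rho(n)=1$. Hence $\|f-g\|_2^2=o(N)$. The
divisors occurring are at most $N^{2/3}\le D$, since $0.365\gamma>1/3$. In
cases (i) and (ii) we have
\begin{equation}\label{graham}
|f-g|\le I|\Omega|\,|f-\Lambda_R|,\qquad
\sum_{n\le N}(f(n)-\Lambda_R(n))^2=N\log(N/R)+O(N).
\end{equation}
The second formula follows from the Prime Number Theorem and Graham's
estimate [3], namely $\sum_{n\le N}\Lambda_R(n)^2=N\log R+O(N)$ for
$1\le R\le N$.

Let $\ep_1>0$ be small. We choose $P$, divisible by $Y^{600}$, with
$0\le P\le1$ on $[0,1]$, and with
\[P(Y)\ge1-\ep_1\quad(t\le Y\le1),\qquad
P(Y)\le\ep_1Y^{300}\quad(0\le Y\le t').\]
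For example one may take $1-(1-Y^k)^{J}$, with $J=[(2/(t+t'))^k]$ and $k$
large. Let $F$ be as in Lemma 11. We claim that if $\ep_1$, and then
$\eta$, are small enough, we have
\begin{equation}\label{claim}
\Big|\sum_n(g(n)-\lambda I(n))F(n)\Big|\le\ep\lambda N.
\end{equation}

We first replace $g$ by a function $\tilde g$ to which \S 4 applies. In
case (i) we take $\tilde g=g$. In the other cases $g=I\rho K$, where
\[K(n)=\sum_{d|n,\,d\le D}\rho(d)a_d\one_{J_d}(n),\qquad a_d\ll_*\LL,\]
so that $K(n)\ll_*\LL$. Let $y=N^{\delta_0}$ and
$\vartheta(n)=\Omega_{\psi_1}(\prod_{p|n,\,p\le y}p)$, where $\psi_1$ is
supported on $[-\delta,\delta]$. Let $\rho_y$ indicate that there is no
prime factor in $(y,N^{\theta_0}]$, and set
$\tilde g=I\vartheta\rho_yK$. By (\ref{Omega}), both $g$ and $\tilde g$
are $\ll_*\Psi_1$, uniformly in $\delta_0$. They agree unless $n$ has a
prime factor $p\le y$. The standard upper bound for sums of non-negative
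multiplicative functions therefore gives
\[\sum_n|g(n)-\tilde g(n)|\ll\sum_{p\le y}\ \sum_{n\le N,\,p|n}\Psi_1(n)
\ll N\sum_{p\le y}\frac{\log p}{p\LL}\ll\delta_0N.\]
Lemma 10 shows that $\sum\Psi F^2\ll N$. Thus
$\sum(g-\tilde g)F\ll\delta_0^{1/2}N$ by Cauchy's inequality. This is
acceptable, since $\delta_0$ may be chosen after $P$ and $m$.

Put $g_0=\tilde g-\lambda I$. For a suitable $A$ we have
\begin{equation}\label{g0}
\int_{\A_{t'}\setminus\MM}|\hat g_0|^2d\alpha\ll N\LL^{-2}.
\end{equation}
For $\lambda I$, and for $\tilde g$ in case (i), this follows from Lemma
6. In the other cases we insert Buchstab's identity
\[\rho_y(n)=1-\sum_{n=pn',\ y<p\le N^{\theta_0}}
\one(n'\mbox{ has no prime factor in }(y,p)).\]
The first term produces $I\vartheta K$, a sum as in Lemma 6 with divisors
up to $DN^\delta$. In the second we have $\vartheta(pn')=\vartheta(n')$,
and the divisors $d$ in $K$ divide $n'$. For given $n'$ and $d$, the
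remaining conditions confine $p$ to an interval. We separate the
variables by Fourier inversion, at the cost of a factor $O(\LL)$, and
divide the range of $p$ dyadically. The resulting sums have the shape in
Lemma 7, with $b(n')\ll\LL\tau(n')^2$. This proves (\ref{g0}).

Now $\sum g_0F=\int P(Y)\hat g_0\overline{\hat f_0}\,d\alpha$, and Lemma
10 gives
\[\int_0^1Y^{300}(|\hat g_0|^2+|\hat f_0|^2)d\alpha\ll_*\lambda N.\]
We apply Cauchy's inequality on each of three sets. The set where $Y<t'$
contributes $O_*(\ep_1\lambda N)$, with a constant independent of $P$.
The set $\A_{t'}\cap\MM$ contributes $O_*(\eta^{1/2}\lambda N)$, by Lemma
5. The set $\A_{t'}\setminus\MM$ contributes $o(N)$, by (\ref{g0}) and the
bound $\|f_0\|_2^2\ll N\LL$. This establishes (\ref{claim}).

Finally, put $x=\int P(Y)d\sigma=(\lambda N)^{-1}\sum f_0F$, and note that
$\int P(Y)^2d\sigma\le x$. In case (iii), (\ref{claim}) gives
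$x\le\ep+o(x^{1/2})$, so that $x\le2\ep$. In cases (i) and (ii) we deduce
from (\ref{graham}) and Lemma 11 that
\begin{align*}
\Big|\sum(f-g)F\Big|^2&\le\{N\log(N/R)+O(N)\}\frac{c_\psi}\LL\sum wF^2\\
&\le(\lambda N)^2\Big(c_\psi\frac{\log(N/R)}\LL+o(1)\Big)(x+\ep).
\end{align*}
With (\ref{claim}) this yields $x\le c_\psi\LL^{-1}\log(N/R)+O_*(\ep)$.
Here $8\LL^{-1}\log(N/R)$ equals $5-4\gamma t'+16\delta$ in case (i), and
$4-4\gamma t'+16\delta$ in case (ii). Since
$\sigma(\A_t)\le x/(1-\ep_1)$, Lemma 2 follows.

\section{Completion of the Proof}

Let $U_cg(n)$ be the average of $g(n-2^\nu)$ over $\nu\le L$ with
$\nu\equiv c\pmod m$, and let $U$ be the average of the operators $U_c$.
Their Fourier multipliers are $z_c$ and $z=m^{-1}\sum z_c$, and we have
$|z|^2\le Y$. Define the $V$-periodic weight
\[\varphi(n)=\min\big(1000,\{G_1(n)G_2(N-n)\}^{-1/2}\big),\]
and the bilinear form
\[{\cal R}(g,g')=\sum_n\varphi(n)\,Ug(n)\,U^2g'(N-n).\]
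The number of representations in Theorem 1 is at least
$L^3{\cal R}(f,f)/(1000\LL^2)$, so it is enough to show that
${\cal R}(f,f)\gg N$.

By the Prime Number Theorem for progressions modulo $V$, both
${\cal R}(f_0,\lambda I)$ and ${\cal R}(\lambda I,f_0)$ are $o(N)$. Since
$x\min(1000,x^{-1/2})\ge x^{1/2}-0.001$, Lemma 4 gives
${\cal R}(\lambda I,\lambda I)\ge(0.854-o(1))N$. Hence
\begin{equation}\label{main}
{\cal R}(f,f)\ge(0.854-o(1))N-|{\cal R}(f_0,f_0)|.
\end{equation}

Let $t_0>0$, and write $f_0=f_1+f_2$, where
$\hat f_1=\one_{\A_{t_0}}\hat f_0$. The set $\A_{t_0}$ is symmetric and
has period $1/V$. The corresponding projection therefore commutes with
translations, with reflections, and with multiplication by $V$-periodic
functions. It follows that $f_1$ is supported on integers coprime to $V$,
and that
\[{\cal R}(f_0,f_0)={\cal R}(f_1,f_1)+{\cal R}(f_2,f_2).\]

Romanov's sieve argument, as in [6; \S 5], gives $\|Uf\|_2^2\ll_*N$, and
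(\ref{KP}) gives $\|U(\lambda I)\|_2^2\ll_*N$. Thus
\[|{\cal R}(f_2,f_2)|\le1000\,t_0^{1/2}\|Uf_0\|_2^2\ll_*t_0^{1/2}N.\]
We fix $t_0$, independently of $m$, so that this is at most $0.001N$.

The value $U_{c_1}\cdots U_{c_j}f_1(n)$ vanishes for all but a proportion
$G_j(n)/\lambda$ of the $j$-tuples of classes. So
\[|U^jf_1(n)|^2\le\frac{G_j(n)}\lambda\,m^{-j}\sum_{c_1,\ldots,c_j}
|U_{c_1}\cdots U_{c_j}f_1(n)|^2,\]
and Parseval's identity yields
\[\sum_{G_j(n)\ne0}\frac{|U^jf_1(n)|^2}{G_j(n)}\le
N\int_{\A_{t_0}}Y^jd\sigma\qquad(j=1,2).\]
We apply Lemma 2 at the points of a fine partition of $[t_0,1]$, choosing
$m$ by means of Lemma 3. By partial summation the integral on the right
is then at most $\int_0^1jt^{j-1}{\cal M}(t)dt+\ep$. Now
\begin{align*}
\int_0^1{\cal M}(t)\,dt&=4(0.365)-2\gamma(0.365)^2+0.27<1.48,\\
\int_0^12t{\cal M}(t)\,dt&=4(0.365)^2-\tfrac83\gamma(0.365)^3+(0.27)^2<0.484.
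\end{align*}
Cauchy's inequality therefore shows that
\[|{\cal R}(f_1,f_1)|\le(1.48\times0.484)^{1/2}N<0.847N.\]
From (\ref{main}) we conclude that ${\cal R}(f,f)\ge0.005N$ for all large
even $N$. Theorem 1 will thus be established once we have proved Lemma 1.

\section{Proof of Lemma 1}

We may take $J=[1,\ell]$, with $\ell$ large. Divide the set on which
$Y_J\ge t$ into $O(1)$ parts, on each of which every one of the averages
$z_c$, formed with $\nu\in J$, varies by at most $\ep$. Let ${\cal S}$ be
a part of positive measure, and let $\alpha$ be uniform on ${\cal S}$. Put
$y_c=|\E z_c(\alpha)|$, so that $m^{-1}\sum y_c^2\ge t-2\ep$.

Let $x_\nu$ be the fractional part of $2^\nu\alpha$. Given $x_{\nu+1}$,
the variable $x_\nu$ takes the values $x_{\nu+1}/2$ and
$(x_{\nu+1}+1)/2$, with probabilities $(1+b_\nu)/2$ and $(1-b_\nu)/2$,
say. The entropy of this choice relative to a fair one is
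${\cal H}(b_\nu^2)$, where
\[{\cal H}(b^2)=\frac{(1+b)\log(1+b)+(1-b)\log(1-b)}2
=\sum_{j\ge1}\frac{b^{2j}}{2j(2j-1)}.\]
Let $\tau_c$ be the average of $\E b_\nu^2$ over $\nu\in J$ with
$\nu\equiv c\pmod m$. The chain rule for entropy relative to Lebesgue
measure, and the convexity of ${\cal H}$, give
\begin{equation}\label{entropy}
\log\frac1{{\rm meas}({\cal S})}\ge\sum_{\nu\in J}\E\,{\cal H}(b_\nu^2)
\ge\frac\ell m\sum_c{\cal H}(\tau_c).
\end{equation}

We have $\E(e(x_\nu)|x_{\nu+1})=b_\nu e(x_{\nu+1}/2)$. Hence, for a
suitable angle $\phi_c$, the number $y_c$ is the average of
$\E\,b_\nu\cos(\pi x_{\nu+1}+\phi_c)$ over $\nu\equiv c\pmod m$. By
Cauchy's inequality and the identity $2\cos^2x=1+\cos2x$, it follows that
\[y_c^2\le\tfrac12\tau_c(1+y_{c+1}+\ep).\]
Applying the rearrangement inequality to each term of the power series
for ${\cal H}$, we deduce that
\[\sum_c{\cal H}(\tau_c)\ge
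\sum_c{\cal H}\Big(\frac{2y_c^2}{1+y_{c+1}+\ep}\Big)\ge
\sum_c{\cal H}\Big(\frac{2y_c^2}{1+y_c+\ep}\Big).\]
Since $\ep$ is arbitrary and ${\cal H}$ is continuous on $[0,1]$, the
lemma will follow from (\ref{entropy}) if
\begin{equation}\label{last}
{\cal H}\Big(\frac{2y^2}{1+y}\Big)\ge\gamma y^2\log2\qquad(0\le y\le1).
\end{equation}

Put $\tau=2y^2/(1+y)$ and $R(y)=2{\cal H}(\tau)/\tau$. Then (\ref{last})
asserts that $R(y)\ge(1+y)\gamma\log2$, and we note that
$\gamma\log2<0.65156$. The function $R$ is convex, being a power series
with positive coefficients in the convex function $\tau\ge0$. One
computes that
\[R(0.84)=1.20055\ldots,\qquad R'(0.84)=0.6417\ldots\]
The tangent at $0.84$ thus exceeds $0.66$ at $y=0$, and exceeds
$1.3032>2\times0.65156$ at $y=1$. This proves (\ref{last}), and with it
Lemma 1 and Theorem 1.

\end{document}
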